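\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{theoremx}{Theorem}
\renewcommand{\thetheoremx}{\Alph{theoremx}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\m}{\mathfrak m}
\newcommand{\p}{\mathfrak p}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cO}{\mathcal O}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}

\title{Stable degenerations of singularities in positive characteristic}
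\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the stable degeneration conjecture in every positive characteristic and every dimension: the minimizer of the normalized volume of a klt singularity has a finitely generated graded ring, and degenerates the singularity, after normalization, to a K-semistable Fano cone. Here klt means that all nontrivial real valuations have positive log discrepancy. This includes the klt pairs that have a log resolution and the strongly F-regular pairs.
\end{abstract}

\maketitle

\section{Introduction}

The normalized volume of a valuation $v$ centered at a $d$-dimensional klt singularity $x\in(X,\Delta)$ is the number $A_{X,\Delta}(v)^d\vol(v)$. It was introduced by Li \cite{Li}. The stable degeneration conjecture of Li and Li--Xu \cite{Li,LX} predicts that it has a unique minimizer, which degenerates the singularity to a K-semistable Fano cone. In characteristic zero this was proved in stages. Blum \cite{Blum} found a minimizer, Xu \cite{Xu} showed that it is quasi-monomial, and Xu and Zhuang \cite{XZ21} showed that it is unique; see also \cite{BLQ}. Li and Xu \cite{LX} proved K-semistability assuming that the graded ring of the minimizer is finitely generated. Finite generation was the last step, and is due to Xu and Zhuang \cite{XZ25}, after the global case in \cite{LXZ}.

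These proofs use vanishing theorems, the minimal model program, and boundedness of complements. In characteristic $p$ the vanishing theorems fail, and the lack of resolutions and of minimal models is the main obstacle to a theory of K-stability; see \cite{XZ26}. The closest work that we know is that of Canton \cite{Canton}. Following an observation of Cascini, Musta\c t\u a, and Schwede, he defined the log discrepancy of an arbitrary valuation by means of Cartier maps. He showed that it agrees with the usual one when log resolutions exist, and constructed valuations computing log canonical thresholds of graded sequences on smooth varieties.

We use this log discrepancy, and we call a pair \emph{klt} if it is positive on every nontrivial real valuation. This holds for every strongly F-regular pair. It also holds for every pair that is klt in the divisorial sense and has a log resolution, hence for all such pairs of dimension at most three.

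\begin{theoremx}[Theorems~\ref{fg} and \ref{cone}]\label{A}
Let $x$ be a closed point of a klt pair $(X=\Spec R,\Delta)$ over an algebraically closed field of characteristic $p>0$.
\begin{enumerate}
\item The normalized volume has a minimizer $v$ among the valuations centered at $x$. It is unique up to scaling and quasi-monomial.
\item The graded ring $\gr_vR$ is finitely generated.
\item The normalization $X_0$ of $\Spec\gr_vR$ carries a natural boundary $\Delta_0\ge0$, and $(X_0,\Delta_0)$ is klt. The valuation defined by the grading minimizes the normalized volume at its vertex, and the two minima are equal.
\end{enumerate}
\end{theoremx}

In characteristic zero the minimizing property in (3) is equivalent to K-semistability of the cone \cite{LX}, and we take it as the meaning of that term. The main assertion is (2), which to our knowledge is new even for threefolds. It implies that the minimum is an algebraic number (Corollary~\ref{algebraic}).

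In place of the minimal model program we use a criterion for finite generation. We refer to Section~\ref{sec2} for the precise hypotheses.

\begin{theoremx}[Theorem~\ref{criterion}]\label{B}
Over an uncountable algebraically closed field of characteristic $p$, a bounded graded algebra defined by valuative conditions is finitely generated if it is stable under a set of Cartier maps whose log discrepancy is uniformly positive.
\end{theoremx}

The Cartier maps need not split, so there is no F-purity assumption. Stability under them plays the role of Shokurov's asymptotic saturation \cite{Sho}. Theorem~\ref{B} is proved in Section~\ref{sec3}, and Theorem~\ref{A} in Section~\ref{sec4}.

We do not claim that $\gr_vR$ is normal. Nor do we show that our klt condition follows from the divisorial one for a pair that is not known to have a log resolution.

\section{Compatible filtrations}\label{sec2}

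Throughout, $k$ is algebraically closed of characteristic $p>0$, and valuations are real-valued and trivial on $k$. The letter $C$ denotes a positive constant that may change from line to line. We use the Izumi--Rees theorem \cite{Rees}: a divisorial valuation centered at a closed point $x$ of a normal variety is at most $C\ord_x$ on $\cO_x$, where $\ord_x$ is the $\m_x$-adic order.

In this section $K/k$ is a finitely generated field of transcendence degree $N$, and $B$ is a subalgebra with fraction field $K$, possibly not Noetherian. A \emph{valuation on $B$} is a valuation of $K$ that is nonnegative on $B$. For a subset $I$ we write $u(I)=\inf_{f\in I}u(f)$.

\begin{definition}
\begin{itemize}
\item A \emph{filtration} on $B$ is a function $\chi\colon B\to[0,\infty]$ with $\chi(0)=\infty$, $\chi(f+g)\ge\min\{\chi(f),\chi(g)\}$, and $\chi(fg)\ge\chi(f)+\chi(g)$. It is a \emph{semivaluation} if the last inequality is always an equality and $\chi(1)=0$. Its \emph{homogenization} is the filtration $\hat\chi(f)=\lim\chi(f^n)/n$. We set
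\[\ell_\chi(\lambda)=\dim_kB/\{\chi\ge\lambda\},\qquad \vol(\chi)=\limsup_{\lambda\to\infty}N!\,\ell_\chi(\lambda)/\lambda^N.\]
\item A \emph{Cartier map} is a nonzero additive map $\phi\colon K\to K$ with $\phi(f^qg)=f\phi(g)$ for a power $q>1$ of $p$. The letter $q$ always refers to the map at hand.
\item Let $\cC$ be a set of Cartier maps preserving $B$. A filtration is \emph{$a$-compatible} if
\[\chi(f)\le q\,\chi(\phi(f))+(q-1)a\qquad\text{for all }f\in B,\ \phi\in\cC.\]
\item For a valuation $u$ of $K$, set $A_\phi(u)=\sup\{u(f)/(q-1):\phi(f)=1\}$ and $A_\cC(u)=\sup_{\phi\in\cC}A_\phi(u)$.
\end{itemize}
\end{definition}

The compatibility inequality passes to composites of maps in $\cC$. A valuation on $B$ is $a$-compatible if and only if $A_\cC(u)\le a$. We have
\begin{equation}\label{rules}
A_{\phi^e}(u)=A_\phi(u),\qquad A_{\phi(h\,\cdot)}(u)=A_\phi(u)-u(h)/(q-1).
\end{equation}
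For the first equality, note that $\phi(f)=1$ gives $\phi^e(f^{1+q+\dots+q^{e-1}})=1$.

\begin{example}\label{constructions}
We will use two constructions.
\begin{itemize}
\item \textbf{Sums.} Given $a_i$-compatible filtrations $\chi_1,\dots,\chi_r$, let
\[(\chi_1\boxplus\dots\boxplus\chi_r)(f)=\sup\Big\{\min_j\sum_i\chi_i(f_j): f=\sum_jf_j\Big\}.\]
This is the smallest filtration above the function $\sum\chi_i$. It is $(\sum a_i)$-compatible, because Cartier maps are additive. Up to scaling, these are the geodesics of \cite{XZ21,BLQ}.
\item \textbf{Reductions.} Let $V\supset B$ be a valuation ring with residue field $k$ and algebraically closed fraction field $\Bbbk$. Cartier maps extend to $B\otimes_k\Bbbk$ by $\phi(f\otimes b)=\phi(f)\otimes b^{1/q}$. An $a$-compatible filtration $\tilde\chi$ on $B\otimes V$ gives one on $B$, namely
\[\chi(f)=\sup\{\tilde\chi(F):F\equiv f \bmod B\otimes\m_V\}.\]
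Let $\p$ be the kernel of the multiplication map $B\otimes\Bbbk\to\Bbbk$. The local ring at $\p$ is a localization of $K\otimes\Bbbk$, so it is regular of dimension $N$. As its maximal ideal has $N$ generators, $\ord_\p$ is $N$-compatible. Its reduction $\chi$ satisfies $\ell_\chi(\lambda)\le\lambda^N$ for integers $\lambda\ge1$. Indeed, any $\lambda^N+1$ elements of $B$ satisfy a linear relation modulo $\p^\lambda$, and we can scale it to have coefficients in $V$, one of them a unit.
\end{itemize}
\end{example}

The next lemma is a compatible version of Berkovich's proof that the spectrum of a Banach ring is nonempty \cite[Theorem~1.2.1]{Ber}.

\begin{lemma}\label{dominate}
Let $\chi$ be an $a$-compatible filtration, and let $\Sigma\subset B$ be a multiplicative set on which $\hat\chi$ is finite and additive. There is an $a$-compatible semivaluation $u\ge\chi$ that agrees with $\hat\chi$ on $\Sigma$.
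\end{lemma}
\begin{proof}
We first show that $\hat\chi$ is $a$-compatible. Let $t<\hat\chi(f)$, put $t'=(t-(q-1)a)/q$, and define $\mu(b)=\inf_{n\ge0}(\chi(bf^n)-nt)$. Then $\mu\le\chi$ and $\mu(1)>-\infty$. We have
\[bf^n\phi(f)=\phi\big((bf^n)^{q-1}\cdot bf^{n+1}\big),\]
so $\mu(b\phi(f))\ge\mu(b)+t'$. Hence $\chi(\phi(f)^j)\ge\mu(1)+jt'$ for all $j$, and $\hat\chi(\phi(f))\ge t'$.

Consider the $a$-compatible filtrations $u=\hat u\ge\chi$ with $u(1)=0$ and $u(fg)=u(f)+\hat\chi(g)$ for $f\in B$, $g\in\Sigma$. One of them is $f\mapsto\sup_{g\in\Sigma}(\hat\chi(fg)-\hat\chi(g))$; it is compatible because $\phi(f)g=\phi(fg^q)$. By Zorn's lemma there is a maximal one, $u$. If $u(g)<\infty$, then $f\mapsto\sup_n(u(fg^n)-nu(g))$ is another one, and it lies above $u$. So it equals $u$, and $u(fg)=u(f)+u(g)$.
\end{proof}

Fix a separating transcendence basis $y_1,\dots,y_N$ of $K$. Let $\Phi$ be the Cartier map with $q=p$ that sends $(y_1\cdots y_N)^{p-1}$ to $1$ and kills the other monomials with exponents in $[0,p-1]$. Thus $\Phi(f)\,dy$ is the Cartier operator applied to $f\,dy$, where $dy=dy_1\wedge\dots\wedge dy_N$. We always have $A_\Phi(u)\ge\sum u(y_i)$. Equality holds if the $y_i$ are \'etale coordinates at the center of $u$ on some model and $u$ is monomial in them.

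Now assume that $y_i\in B$. A Cartier map with $q=p^e$ equals $\Phi^e(c\,\cdot)$, where
\[c=\sum_{0\le\beta_i<q}\phi(y^\beta)^q\,(y_1\cdots y_N)^{q-1}y^{-\beta}.\]
So $c\in B$ if $\phi$ preserves $B$. We fix one such $\phi\in\cC$ and its element $c$.

\begin{lemma}\label{basic}
\begin{enumerate}
\item If $0\ne g\in k[y]$ has degree less than $q^e$ in each variable, then $c\in\phi^e(gB)$.
\item The ideals $\phi^e(c^2B)$ increase with $e$. Their union $T$ is the smallest nonzero $\phi$-stable ideal, and $c\in T$. In particular, a compatible semivaluation with $u(c)<\infty$ is a valuation.
\item Let $u$ be a valuation on $B$. Then $u(g)\le A_\Phi(u)\deg_yg$ for $0\ne g\in k[y]$, and
\[\vol(u)\ge A_\Phi(u)^{-N},\qquad \ell_u(\lambda)\le\vol(u)(\lambda+A_\Phi(u))^N/N!.\]
\end{enumerate}
\end{lemma}
\begin{proof}
If $g\ne0$ has degree less than $p^j$ in each variable, then $\Phi^j(y^\beta g)\in k^\times$ for a suitable monomial $y^\beta$. Taking $p^j=q^e$ and multiplying by $c$ gives (1), since $\phi^e=\Phi^j(c^{1+q+\dots+q^{e-1}}\,\cdot)$. In particular $c^2\in c\,\phi(B)\subset\phi(c^2B)$. Every nonzero element of $B$ divides a nonzero element of $k[y]$, so (2) follows.

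The same observation gives $u(g^n)\le(p^j-1)A_\Phi(u)$ whenever $n\deg_yg<p^j$. This proves the first claim in (3), and counting polynomials proves the second. For the third, let $W\subset B$ be a complement to $\{u\ge\lambda\}$. Consider a nonzero sum $f=\sum y^\beta w_\beta^{p^j}$ with $w_\beta\in W$ and $0\le\beta_i<p^j$. Each $w_\beta$ is $\Phi^j$ of a monomial multiple of $f$, so $u(f)<p^j(\lambda+A_\Phi(u))$. Hence $p^{jN}\ell_u(\lambda)\le\ell_u(p^j(\lambda+A_\Phi(u)))$. Let $j\to\infty$.
\end{proof}

\begin{lemma}\label{compare}
If $u\ge u'$ are valuations on $B$ and $\vol(u')<\infty$, then $\vol(u)\,u(f)\le\vol(u')\,u'(f)$ for every nonzero $f\in B$.
\end{lemma}
\begin{proof}
We may assume $u(f)>0$. Then $u'(f)>0$, as $\{u'>0\}$ is a maximal ideal. Choose $g_j\in B$ whose initial forms give a basis of $\gr_{u'}B$ modulo the initial form of $f$. Let $n(\lambda)$ count the $j$ with $u'(g_j)<\lambda$. The initial forms of the $f^ig_j$ are a basis of $\gr_{u'}B$. Therefore $\ell_{u'}(\lambda)=\sum_{i\ge0}n(\lambda-iu'(f))$ and $\ell_u(\lambda)\le\sum_{i\ge0}n(\lambda-iu(f))$. Since $n$ is nondecreasing,
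\[u(f)\ell_u(\lambda)\le\int_0^{\lambda+u(f)}n\le u'(f)\,\ell_{u'}(\lambda+u(f)).\qedhere\]
\end{proof}

We can now state the criterion.

\begin{theorem}[Finite generation criterion]\label{criterion}
Assume that $k$ is uncountable. Let $R$ be a finitely generated $k$-subalgebra of a finitely generated field $L$. Let $B=\bigoplus_{n\ge0}B_nz^n\subset L[z]$ be a graded algebra with $B_0=R$ and fraction field $L(z)$. For each valuation $w$ of $L$ that is nonnegative on $R$, put $\sigma_w=\inf_{n>0}w(B_n)/n$. Let $\cC$ be a nonempty set of Cartier maps of $L$. Suppose that:
\begin{enumerate}
\item[(i)] $B_n=\{f\in L:w(f)\ge n\sigma_w\text{ for all }w\}$, and there is a finitely generated $R$-module $M\subset L$ with $B_n\subset M^n$ for all $n$;
\item[(ii)] $\phi(B_{qn})\subset B_n$ for all $\phi\in\cC$ and all $n$;
\item[(iii)] for each nonzero $g\in B_n$ there is a $C$ with $w(g)-n\sigma_w\le C\,A_\cC(w)$ for all $w$.
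\end{enumerate}
Then $B$ is finitely generated.
\end{theorem}

\section{Proof of the finite generation criterion}\label{sec3}

We first show that $B$ is the section ring of a nef divisor, and then that this divisor is semiample.

Extend each $\phi\in\cC$ to $K=L(z)$ by sending $fz^n$ to $\phi(f)z^{n/q}$ if $q\mid n$, and to $0$ otherwise. These maps preserve $B$. Write $A=A_\cC$. Choose the $y_i\in B$ homogeneous and fix $\phi,c,T$ as in Section~\ref{sec2}. Then $c$ is homogeneous and $T=\bigoplus T_nz^n$ is graded. We write $T_{<n}$ and $T_{\ge n}$ for the corresponding sums of graded pieces.

For a valuation $u$ on $B$, let $\sigma(u)$ be the infimum of $u(f)/\deg f$ over homogeneous $f$ of positive degree. Applying (iii) to $c$, and using \eqref{rules} and $A(u|_L)\le A(u)$, we get
\begin{equation}\label{bound}
A(u)\le A_\Phi(u)\le C\big(A(u)+\sigma(u)\big).
\end{equation}

The ideal $T$ is spanned by the elements $s=\phi^{e_0}(cf)$ with $f\in cB$ homogeneous. We call them \emph{standard}. For $e\gg0$ we have $c=\phi^e(g_e)$ with $g_e\in cB$ homogeneous, so
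\begin{equation}\label{standard}
s=\phi^{e_0+e}(g_ef^{q^e}),\qquad g_e\in T.
\end{equation}

\begin{lemma}\label{top}
For every $a\ge1$ there is a $\gamma>0$ with the following property. Let $\chi$ be an $a$-compatible filtration with $\ell_\chi(\lambda)\le(a\lambda)^N$ for integers $\lambda\ge1$. Let $s$ be standard of degree $n$, and let $1\le l\le n-\deg c$. Then there are an integer $e$, a homogeneous $g\in T$, and $F\in B$ such that
\[\deg g\ge(n-l-1)q^e,\qquad\chi(F)\ge\gamma lq^e,\qquad\phi^e(gF)\in s+T_{<n}.\]
\end{lemma}
\begin{proof}
Let $J_\lambda$ be the ideal spanned by the top-degree components of the elements of $\{\chi\ge\lambda\}$. It has colength $\ell_\chi(\lambda)$. These ideals define a filtration $\chi'$. It is $a$-compatible, because a map in $\cC$ sends the top component of an element to zero or to the top component of its image.

We claim that every valuation $u\ge\chi'$ with $A(u)\le a$ has $\sigma(u)\ge1/m$, where the integer $m$ depends only on $a$ and our fixed data. Suppose $\sigma(u)<1/m$. There are homogeneous $b$ of arbitrarily large degree $\nu$ with $u(b)\le\nu/m$. Fix $\delta>0$ with $\delta\deg y_i<1$ for all $i$, and let $W$ be the space of polynomials in $y$ with $\deg_y\le\delta\nu$. The graded spaces $W,bW,\dots,b^{m-1}W$ occupy disjoint ranges of degrees. By \eqref{bound} and Lemma~\ref{basic}(3), $u<C\nu$ on their nonzero elements, where $C$ is an integer independent of $m$. So their sum meets the graded ideal $J_{C\nu}$ trivially. This gives $m\delta^N/N!\le(aC)^N$, which bounds $m$.

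Take $0<\gamma<1/m$, and let $f\in cB$ be homogeneous of positive degree. If $\hat\chi'(f)$ is finite, Lemmas~\ref{dominate} and \ref{basic}(2) give a valuation $u$ as above with $u(f)=\hat\chi'(f)$. So in any case $\hat\chi'(f)>\gamma\deg f$. Hence, for $j\gg0$, the power $f^j$ is the top component of some $F$ with $\chi(F)\ge\gamma j\deg f$.

Now use \eqref{standard} with $e\gg0$, and put $Q=q^{e_0+e}$. Since $q^e\deg f\ge(n-\deg c)Q$, we can choose $j\le q^e$ with $lQ\le j\deg f\le(l+1)Q$. Take the corresponding $F$, the element $g=g_ef^{q^e-j}$, and the exponent $e_0+e$.
\end{proof}

An \emph{arc} of a function field is a valuation induced by a $k$-embedding into some $k((t^{1/m}))$. Since $k[[t]]$ has infinite transcendence degree, there is an arc centered at any closed point of any model. There are also arcs transversal to a given prime divisor at a general point.

\begin{lemma}\label{periodic}
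There is an integer $n_0$ such that, for every arc $w$ of $L$ that is nonnegative on $R$, the number $\min_{m\le n<m+n_0}(w(T_n)-n\sigma_w)$ is independent of $m\ge0$.
\end{lemma}
\begin{proof}
First let $u$ be an arc of $K$ that is nonnegative on $B$. Let $V\supset B$ be the valuation ring of the algebraic closure of $k((t))$, and let $\chi$ be the reduction of $\ord_\p$ from Example~\ref{constructions}. Take $\gamma$ from Lemma~\ref{top} for $a=N$, an integer $l\ge N/\gamma$, and $n_0=l+1+\deg c$.

Let $s$ be standard of degree $n\ge m+n_0$. The element $F$ of Lemma~\ref{top} lifts to $\tilde F\in B\otimes V$ with $\ord_\p\tilde F\ge Nq^e$. Then $\phi^e(g\tilde F)$ lies in $\p\cap(T_{\ge m}\otimes V)$, and it reduces to $s$ plus terms of lower degree. Multiplying out in $V$, we find
\[s\in(T_{\ge m}\cap T_{<n})+\m_VT_{\ge m}.\]
So the least degree in which $u(T_{\ge m})$ is attained is less than $m+n_0$.

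Next we show that
\begin{equation}\label{det}
0\le u(T_{\ge m})-u(T)\le Cm\,\sigma(u),
\end{equation}
with $C$ independent of $u$. Choose $e_1$ with $T_{<n_0}\subset\phi^{e_1}(c^2B)$. Let $O\subset K$ be the discrete valuation ring of $u$; then $T_{<n_0}$ generates $TO$. For $e>e_1$ put $Q=q^e$, and let $\Lambda\subset K^{1/Q}$ be the $O$-module generated by $T^{1/Q}$. The maps $f^{1/Q}\mapsto\phi^e(y^\beta f)$ with $0\le\beta_i<Q$ form a basis of the $K$-dual of $K^{1/Q}$ and send $\Lambda$ into $TO$. So $\Lambda$ is free of rank $Q^N$. Those with $\beta_i<q^{e-e_1}$ define a map
\[\Psi\colon\Lambda\to(TO)^{\oplus q^{(e-e_1)N}}.\]
A nonzero $k$-linear combination of its coordinates is given by $\phi^e(g\,\cdot)$, where $g\in k[y]$ has degree less than $q^{e-e_1}$ in each variable. By Lemma~\ref{basic}(1), $c^2\in\phi^{e-e_1}(gT)$, so this combination maps onto $TO$. The residue field of $O$ is $k$, so $\Psi$ is surjective by Nakayama's lemma.

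If $f\ne0$ is homogeneous of degree $mQ$, then $\Psi(f^{1/Q}\Lambda)$ has all coordinates in $T_{\ge m}O$. Multiplication by $f^{1/Q}$ has determinant $f^{Q^{N-1}}$. Comparing colengths gives
\[q^{(e-e_1)N}\big(u(T_{\ge m})-u(T)\big)\le Q^{N-1}u(f).\]
Choose $f$ with $u(f)$ minimal and let $e\to\infty$ to get \eqref{det}.

Finally, for a rational number $\rho>-\sigma_w$, extend $w$ to an arc $u$ of $K$ with $u(z)=\rho$. It is nonnegative on $B$. We have shown that $u(T_{\ge m})=\min_{m\le n<m+n_0}(w(T_n)+n\rho)$, and $\sigma(u)=\sigma_w+\rho$. Let $\rho\to-\sigma_w$ in \eqref{det}.
\end{proof}

Veronese subalgebras of $B$ satisfy the hypotheses of Theorem~\ref{criterion}, and it suffices to prove the theorem for one of them.

\begin{lemma}\label{model}
After passing to a Veronese subalgebra, there are a normal variety $Y$ with function field $L$, projective over $\Spec R$, and Cartier divisors $P$ and $G$ on $Y$ such that:
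\begin{enumerate}
\item $T_n\subset H^0(nP-G)$ for all $n$, and at each point of $Y$ the space $T_n$ generates $\cO(nP-G)$ for infinitely many $n$;
\item $P$ is nef over $\Spec R$, and $B_n=H^0(nP)$ for all $n$.
\end{enumerate}
\end{lemma}
\begin{proof}
Lemma~\ref{periodic} for $m=0$ and $m=n_0$ gives, for every arc,
\[\sigma_w=\min_{n_0\le n'<2n_0}\ \max_{n<n_0}\ \frac{w(T_{n'})-w(T_n)}{n'-n},\]
where zero modules are omitted. After blowing up finitely many fractional ideals, the right side is $-w(P)$ for a $\QQ$-Cartier divisor $P$ on a normal model $Y$. Pass to a Veronese subalgebra to make $P$ Cartier, and define $T$ and $n_0$ anew. Blow up again so that $\sum_{n<n_0}T_n\cO(-nP)=\cO(-G)$ is invertible. The constant in Lemma~\ref{periodic} is then $w(G)$. Arcs transversal to prime divisors give $B_n\subset H^0(nP)$ and $T_n\subset H^0(nP-G)$. Arcs centered at closed points give the rest of (1).

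By (1), each complete curve has nonnegative degree on $nP-G$ for infinitely many $n$, so $P$ is nef. Also (1) gives $\sigma_w\le-w(P)$ for every valuation $w$ that is nonnegative on $R$. Hence $H^0(nP)\subset B_n$ by (i).
\end{proof}

For a line bundle $P$ on a scheme $Y$, put $U=\Spec_Y\bigoplus_{n\ge0}P^{\otimes n}$. Let $\overline U=U\sqcup Y_\infty$ be its compactification to a $\mathbb P^1$-bundle, and let $H$ be the divisor $Y_\infty$, so that $H|_{Y_\infty}=P$. If $Y$ is projective, the following are equivalent: $P$ is semiample; $U$ is proper over an affine scheme; on each fiber of $U\to Y$ some global function of $U$ is nonconstant.

Suppose that $P$ is nef. Then so is $H$, and a complete curve in $U$ either lies in the zero section or misses it. We call two closed points of $U$ \emph{linked} if they are joined by a chain of complete curves in $U$.

We recall two theorems that are special to characteristic $p$. By Keel \cite[Theorem~1.9]{Keel}, a nef line bundle on a projective scheme is semiample if it is semiample on the union of the subvarieties on which it is not big. By Koll\'ar \cite[Theorem~6]{Kol}, a finite set-theoretic equivalence relation on a reduced scheme $Z$ of finite type has a geometric quotient, over which $Z$ is finite. The quotient is affine if $Z$ is, by Chevalley's theorem. The gluing step below is a variant of \cite[Theorem~1.3]{CT}.

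\begin{lemma}\label{semiample}
Let $P$ be a nef line bundle on a projective scheme $Y$ over an uncountable $k$. Suppose that:
\begin{enumerate}
\item[(a)] the closure in $U$ of each linkage class is complete;
\item[(b)] for each subvariety $W\subset Y$ with $P^{\dim W}\cdot W=0$, every closed point of $U|_W$ off the zero section lies on a complete curve in $U|_W$.
\end{enumerate}
Then $P$ is semiample.
\end{lemma}
\begin{proof}
The hypotheses pass to closed subschemes. By induction, $P$ is semiample on those of smaller dimension.

Let $W$ be an irreducible component of $Y_{\rm red}$. We show that $P$ is semiample on its normalization $W^\nu$. If $P|_W$ is big, this follows from Keel's theorem. Otherwise, by (b) and uncountability, there is a flat family of curves covering $\overline U|_W$, over a projective variety $\mathcal B$, whose general member is integral and lies in $U$. Every member is connected and $H$-trivial, so it lies in $U$ or in $Y_\infty$. Every member also meets $\overline U|_D$, where $D\subset W$ is a fixed ample divisor. After a proper surjective base change, the family has a section that maps into $\overline U|_D$.

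The preimage of $U|_W$ in the total space is therefore proper over $U|_D$, and hence over an affine scheme. Its normalization $U'$ maps properly onto $U|_{W^\nu}$. By Stein factorization and normality, global functions on $U'$ are integral over those on $U|_{W^\nu}$. If the latter were all constant on some fiber, the former would all be constant on a closed curve dominating that fiber. Such a curve is not complete, which is a contradiction.

So the normalization $U^\nu$ of $U_{\rm red}$ has a proper surjection with connected fibers onto an affine scheme $Z$. Let $E_1\subset Z\times Z$ be the image of $U^\nu\times_UU^\nu$, and let $E_n$ be its $n$-fold composite as a relation. Each $E_n$ is closed and finite over both factors. By (a), the classes of $\bigcup E_n$ are finite. The sets $\{\zeta:E_{n+1}(\zeta)\ne E_n(\zeta)\}$ are thus constructible and decreasing, with no closed point in common. As $k$ is uncountable, one of them is empty. So some $E_n$ is a finite equivalence relation.

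Its quotient $Z'$ is affine, and $U^\nu\to Z'$ is proper. A function on $Z'$ is constant on the fibers of $U^\nu\to U$, so some $p^e$-th power of it descends to $U$. This gives a nonconstant function on each fiber of $U\to Y$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{criterion}]
Take $Y,P,G$ from Lemma~\ref{model}, so that $B=\Gamma(U,\cO_U)$. Over an uncountable field of characteristic $p$, a line bundle is relatively semiample for a projective morphism if it is semiample on all closed fibers \cite[Theorem~1.2]{CT}. So it suffices to check (a) and (b) on the closed fibers of $Y\to\Spec R$.

Off the zero section we have $T\cO_U=\cO_U(-G)$. An element of $T_{<n+1}$ is a section of $nH-G$ on $\overline U$, and its restriction to $Y_\infty$ is its component of degree $n$.

Let $x\in U$ be a closed point off the zero section, and let $u$ be a divisorial valuation centered at $x$. Then $A_\Phi(u)<\infty$, $\ell_u(\lambda)=O(\lambda^N)$, and $\sigma(u)=0$ by Lemma~\ref{model}(1). Apply Lemma~\ref{top} to $u$ with $l=n-\deg c$. We find that for every $\eta\in Y_\infty$ and infinitely many $n$ there is
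\begin{equation}\label{sections}
s_n\in T\cap H^0(nH-G)\quad\text{with}\quad s_n(\eta)\ne0,\qquad u(s_n)\ge\gamma n-C.
\end{equation}

\emph{Condition (b).} Let $\Gamma\subset\overline U$ be an integral complete curve through $x$ that meets $Y_\infty$ at $\eta$. The section $s_n$ is not identically zero on $\Gamma$. By Izumi--Rees it vanishes at $x$ to order at least $\gamma'n-C$, where $\gamma'>0$ is independent of $\Gamma$. Letting $n\to\infty$ gives $H\cdot\Gamma\ge\gamma'\operatorname{mult}_x\Gamma$. So if $x\in U|_W$ lies on no complete curve in $U|_W$, then $H$ has positive Seshadri constant at $x$ on $\overline U|_W$. In that case $P^{\dim W}\cdot W=H^{\dim W+1}\cdot\overline U|_W>0$.

\emph{Condition (a).} This is clear for points of the zero section. Let $x$ and $u$ be as above, and let $u'$ be divisorial and centered at another closed point $x'$ off the zero section. Suppose that the homogenization of $u\boxplus u'$ is finite at $c$. Lemma~\ref{dominate} gives a valuation $u''\ge u+u'$ with $A(u'')\le A(u)+A(u')$. It has positive volume by \eqref{bound} and Lemma~\ref{basic}(3). So $u''\le Cu'$ by Lemma~\ref{compare}, and $\sigma(u'')=0$. The same three results now give
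\begin{equation}\label{uniform}
u\le C\big(A(u)+A(u')\big)^N\vol(u')\,u'\quad\text{on }B,
\end{equation}
with $C$ independent of $u$ and $u'$.

The supposition holds if $x$ and $x'$ lie on an integral complete curve $\Gamma\subset U$. Otherwise, in \eqref{standard} we could write $f^{q^e}=f_1+f_2$ with $u(f_1)/q^e$ and $u'(f_2)/q^e$ arbitrarily large. Every $s\in T$ would then be a sum $s_1+s_2$ of elements of $T$ with $u(s_1)$ and $u'(s_2)$ arbitrarily large. By Izumi--Rees, both restrict to zero as sections of $\cO(-G)|_\Gamma$. This contradicts $T\cO_U=\cO_U(-G)$ along $\Gamma$.

Following a chain of curves, we get $u\le C'u'$ for some $C'$ whenever $x'$ is linked to $x$. Then $u\boxplus u'\le(C'+1)u'$, so \eqref{uniform} holds for all such $x'$.

Let $W$ be a component of the closure of the class of $x$. Choose a prime divisor $E$ dominating $W$ on a normal blowup of $U$; if $W=U$, take $E=U$ and $\ord_E=0$. The closed points $x''\in E$ that lie over points linked to $x$ are dense in $E$. On a dense open subset of $E$ the blowup is smooth, $A_\Phi(\ord_{x''})$ is constant, and $\vol(\ord_{x''})\le1$. By \eqref{uniform} we have $u\le C\ord_{x''}$ for a dense set of $x''$, with one constant $C$. Hence $u\le C\ord_E$ on $B$.

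If $W$ is not complete, its closure in $\overline U$ contains a point $\eta\in Y_\infty$. The sections in \eqref{sections} then have $\ord_E(s_n)=\ord_E(G)$ and $u(s_n)\to\infty$, a contradiction.
\end{proof}

\section{Application to normalized volumes}\label{sec4}

Let $X=\Spec R$ be a normal variety of dimension $d\ge1$ with function field $K$, and let $x$ be a closed point with ideal $\m$. Let $\Delta\ge0$ be a $\QQ$-divisor with $K_X+\Delta$ $\QQ$-Cartier. After shrinking $X$, there is a rational pluricanonical form $\omega=\rho\,(dy)^{\otimes m}$ with divisor $-m\Delta$. The \emph{log discrepancy} of a valuation on $R$ is
\[A(u)=A_\Phi(u)+u(\rho)/m.\]
It does not depend on $y$: if $dy'=J\,dy$, then $\Phi'=\Phi(J^{1-p}\,\cdot)$. It is the usual log discrepancy on quasi-monomial valuations.

Let $\cC$ consist of the maps $\phi=\Phi^e(h\,\cdot)$ with $0\ne h^m\rho^{q-1}\in R$. By \eqref{rules},
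\[A_\phi(u)=A(u)-\frac{u(h^m\rho^{q-1})}{m(q-1)}.\]
In particular $A_\phi\le1$ on the prime divisors of $X$, so $\phi$ preserves $R$. For a suitable fixed $b\in R$, the choices
\begin{equation}\label{approx}
h=b\,\rho^{-\lfloor(q-1)/m\rfloor}
\end{equation}
give maps in $\cC$ with $A_\phi(u)\to A(u)$ as $q\to\infty$. Thus $A=A_\cC$.

We assume that the pair is \emph{klt}, that is, $A(u)>0$ for all nontrivial valuations on $R$. If the pair is divisorially klt and has a log resolution, this follows from $A_\Phi(u)\ge\sum u(y_i)$ in coordinates at the center of $u$. If it is strongly F-regular and $u(f)>0$ with $0\ne f\in R$, some $\phi\in\cC$ has $\phi(f)=1$, so again $A(u)>0$.

Take $y_i\in R$, and fix $\phi,c,T$ as in Section~\ref{sec2} with $B=R$. The volume of a valuation centered at $x$ is a limit \cite{Cut}. Its normalized volume is $A(u)^d\vol(u)$, which is read as $\infty$ if $A(u)=\infty$.

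\begin{lemma}\label{uniformklt}
There is a $C$ such that $u(c)\le CA(u)$ and $A_\Phi(u)\le CA(u)$ for every algebraically closed $k'\supset k$ and every valuation $u$ on $R\otimes k'$ trivial on $k'$. If $u$ is a valuation on $R$ centered at $x$ with $A(u)<\infty$, then $u$ and $\ord_x$ are each bounded by a multiple of the other.
\end{lemma}
\begin{proof}
Suppose there are valuations $u_i$ on $R$ with $u_i(c)=1$ and $A(u_i)\to0$. Their limit along an ultrafilter is a $0$-compatible semivaluation with $u(c)=1$. By Lemma~\ref{basic}(2) it is a valuation, which contradicts the klt condition. So $u(c)\le CA(u)$. This persists over $k'$, because $A(u|_R)\le A(u)$. Also $A_\Phi(u)\le A(u)+u(c)$ by \eqref{rules}.

For the last claim, let $E$ be a divisorial valuation centered at $x$. By Izumi--Rees, $E\le C\ord_x\le C'u$. Since $\vol(u)>0$, Lemma~\ref{compare} bounds $u$ by a multiple of $E$.
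\end{proof}

The next proof adapts the generic limits of \cite{Blum} and the convexity argument of \cite{XZ21,BLQ}.

\begin{lemma}\label{minimizer}
The normalized volume has a unique minimizer $v$ with $A(v)=1$. There is an uncountable algebraically closed $k^*\supset k$ such that the valuation ideals of the minimizer on $R\otimes k^*$ are extended from those of $v$.
\end{lemma}
\begin{proof}
\emph{Uniqueness.} Let $u$ and $v$ be minimizers with $A=1$. By Lemma~\ref{uniformklt}, $\frac12u\boxplus\frac12v$ is bounded by a multiple of $v$. So Lemma~\ref{dominate} gives a valuation $w\ge(u+v)/2$ with $A(w)\le1$, and $\vol(w)\ge\vol(v)$ by minimality.

Choose $f_j\in R$ lifting bases of the bigraded pieces of the two filtrations $u$ and $v$. Put $u_j=u(f_j)$ and $v_j=v(f_j)$. Then $\epsilon^d\sum e^{-\epsilon u_j}$ and $\epsilon^d\sum e^{-\epsilon v_j}$ both tend to $\vol(v)$ as $\epsilon\to0$. Moreover $\ell_w(\lambda)\le\#\{j:u_j+v_j<2\lambda\}$. It follows that
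\[\epsilon^d\sum_j\big(e^{-\epsilon u_j/2}-e^{-\epsilon v_j/2}\big)^2\to0.\]
Suppose $u(f)=(1+2\delta)v(f)$ for some $0\ne f\in\m$ and $\delta>0$. Put $\lambda=nv(f)$. The image of $f^nR$ in $R/\{v\ge(1+\delta)\lambda\}$ has dimension $\ell_v(\delta\lambda)$. So at least that many indices satisfy $v_j<(1+\delta)\lambda$ and $u_j\ge(1+2\delta)\lambda$. With $\epsilon=1/\lambda$ this contradicts the limit above. Hence $u\le v$, and $u=v$ by symmetry.

\emph{Existence.} Let $\nu$ be the infimum of the normalized volume at $x$ over all algebraically closed extensions of $k$. It is positive by Lemmas~\ref{basic}(3) and \ref{uniformklt}. Choose valuations $v_i$ over fields $k_i$ with $A(v_i)=1$ and $\vol(v_i)\to\nu$. Let $k^*$ be a nonprincipal ultraproduct of the $k_i$. An element $f\in R\otimes k^*$ is represented by elements $f_i\in R\otimes k_i$, and we set $v^*(f)=\lim v_i(f_i)$.

This semivaluation is $1$-compatible and finite at $c$, so it is a valuation. Linear relations pass to the ultraproduct, so Lemma~\ref{basic}(3) gives
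\[\ell_{v^*}(\lambda)\le\lim\ell_{v_i}(\lambda)\le\nu(\lambda+C)^d/d!.\]
As $v^*$ vanishes outside the ideal of $x$, it is centered at $x$ and attains $\nu$. By uniqueness it is invariant under $\operatorname{Aut}(k^*/k)$, whose fixed field is $k$. So its valuation ideals are extended from $R$, and $v=v^*|_R$ is a minimizer.
\end{proof}

From now on $v$ denotes this minimizer and $S=\gr_vR$. We write $\bar f$ for the initial form of $f$. Suppose that $u\ge\mu v$ is a valuation on $R$, with $\mu>0$. Lemma~\ref{compare} for $u/\mu\ge v$ and the minimality of $v$ give
\begin{equation}\label{rigid}
\mu^{d-1}u(f)\le A(u)^d\,v(f)\quad\text{for all }0\ne f\in R.\qquad\text{In particular, }\mu\le A(u).
\end{equation}

\begin{lemma}\label{abhyankar}
The valuation $v$ is Abhyankar, that is, $S$ has transcendence degree $d$.
\end{lemma}
\begin{proof}
Extend $v$ to $\Bbbk=\overline K$. Choose a valuation ring $V$ of $\Bbbk$, inside that of $v$, with residue field $k$. It contains $R=k+\m$. Let $\p$ be as in Example~\ref{constructions}. On $R\otimes\Bbbk$ we allow filtrations to take negative values. Put
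\[\tilde v(F)=\sup\Big\{\min_i\big(v(f_i)+v(a_i)\big):F=\sum f_i\otimes a_i\Big\},\qquad\tilde\chi_s=\tilde v\boxplus s\ord_\p\quad(s>0).\]
The reduction $\chi_s$ of $\tilde\chi_s|_{R\otimes V}$ is $(1+sd)$-compatible, and $\chi_s\ge v$.

We check that $\hat\chi_s(c)<\infty$. Applying $v$ after the multiplication map $R\otimes\Bbbk\to\Bbbk$ gives a semivaluation that dominates $\tilde\chi_s$. As $R$ is Noetherian, $\phi^e(cT)=T$ for some $e$, so $\phi^{n+e}(c^{q^n}T)=T$ for all $n$. Let $b\in T$ generate $TV$, and let $F\in R\otimes V$ lift $c^{q^n}$. For some $g\in T$ we have $\phi^{n+e}(gF)\in b\otimes1+T\otimes\m_V$. The image of this element in $V$ is a unit times $b$. Hence $\tilde\chi_s(F)\le q^{n+e}(v(b)+1+sd)$, as required. By Lemma~\ref{dominate}, there is a valuation $u_s\ge\chi_s$ with $A(u_s)\le1+sd$.

Suppose that $S$ has transcendence degree less than $d$. Since $k$ is perfect, $\Omega_{\Frac S/k}$ has dimension less than $d$. In $\mathcal G=\gr_v\Bbbk$ every nonzero homogeneous element is a unit, so graded $\mathcal G$-modules are free. Let $\bar\p$ be the kernel of $S\otimes\mathcal G\to\mathcal G$. Since $\bar\p/\bar\p^2=\Omega_{S/k}\otimes_S\mathcal G$, the rank of $(S\otimes\mathcal G)/\bar\p^\lambda$ is $O(\lambda^{d-1})$. On the other hand, $\dim S_{<n}\sim\vol(v)n^d/d!$. So for a large integer $n$ and $\lambda=d^2n$ there is a nonzero homogeneous element $\sum\bar f_i\otimes\bar a_i\in\bar\p^\lambda$, with the $\bar f_i$ linearly independent and of degree less than $n$.

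Scale so that all $a_i$ lie in $V$ and one of them is $1$. Then $F_0=\sum f_i\otimes a_i$ reduces to some $f\in R$, and $v(f)<n$ is the common value of $v(f_i)+v(a_i)$. The ideal $\bar\p$ is generated by the elements $\bar g\otimes1-1\otimes\bar g$, which lift to $\p$. Hence there is $F\in\p^\lambda$ with $\tilde v(F-F_0)>v(f)$. For small $s$ this gives $\tilde\chi_s(F_0)\ge v(f)+s\lambda$. By \eqref{rigid},
\[v(f)+s\lambda\le u_s(f)\le(1+sd)^dv(f).\]
Letting $s\to0$, we get $\lambda\le d^2v(f)<d^2n$, a contradiction.
\end{proof}

By Knaf and Kuhlmann \cite[Theorem~1.1]{KK}, an Abhyankar valuation over a perfect field has a smooth center on some model. The local ring there can be taken to have dimension equal to the rational rank, and any given finite subset of the valuation ring can be made monomial in a regular system of parameters.

So $v$ dominates a regular local ring $O$, which is a localization of some $R[a_1/b,\dots,a_n/b]$ with $a_j,b\in R$. It has regular parameters $y_1,\dots,y_r$ whose values $t_1,\dots,t_r$ are linearly independent over $\QQ$. Thus $v=v_t$, where $v_\tau$ denotes the monomial valuation with weights $\tau\in\RR_{>0}^r$. This proves Theorem~\ref{A}(1). For each $f\in K^\times$, the function $\tau\mapsto v_\tau(f)$ is linear near $t$. The same is then true of $A(v_\tau)$.

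If $\kappa$ is the residue field of $O$, then $S$ is a $\ZZ^r$-graded subalgebra of $\kappa[y_1,\dots,y_r]$ with the same fraction field. Choose a valuation $\kappa^\times\twoheadrightarrow\ZZ^{d-r}$ with residue field $k$. Together with the grading, it gives $S$ a homogeneous basis indexed by a semigroup $\Gamma$ that generates $\ZZ^d$. The $v$-degree is a linear function $\xi$ on the closed cone $\Theta$ spanned by $\Gamma$. A finitely generated subsemigroup that generates $\ZZ^d$ contains all lattice points in a translate of its cone \cite{KaKh}. Therefore
\begin{equation}\label{okounkov}
\vol(v)=\int_\Theta e^{-\xi},
\end{equation}
and $S$ has finitely generated graded subalgebras whose volume is arbitrarily close to $\vol(v)$.

The next lemma recognizes $v$ from finitely many of its values.

\begin{lemma}\label{finiteset}
There is a finite set $\Sigma\subset R$ with the following property. If $u\ge\frac34v$ is a valuation with $A(u)\le1$, and $u\ge v$ on $\Sigma$, then $u=v$.
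\end{lemma}
\begin{proof}
Write $1-\eta=\inf u(f)/v(f)$, over $0\ne f\in\m$. By \eqref{rigid}, $0\le\eta\le\frac14$ and $u\le(1+C\eta)v$, where $C$ depends only on $d$. Choose $0<\epsilon<\frac12$ with $C\epsilon<1$, and $\delta>0$ with $2^d\delta<(1-\delta)\epsilon^d$. Let $\Sigma$ be a finite set whose initial forms generate a subalgebra of volume at least $(1-\delta)\vol(v)$. Choose monomials in $\Sigma$ whose initial forms are a basis of this subalgebra, and let $W\subset R$ be their span. Then $u\ge v$ on $W$.

Let $f$ be a high power of a given nonzero element of $\m$, and put $n=v(f)$. The chosen monomials of value less than $\epsilon n$ span a space of larger dimension than $R/(W+\{v\ge2n\})$. So there is $g\ne0$ with $v(g)<\epsilon n$ and $fg=h+h'$, where $h\in W$ and $v(h')\ge2n$. Now $u(h)\ge v(h)=v(fg)$ and $u(h')\ge\frac32n\ge v(fg)$. Hence $u(fg)\ge v(fg)$, and
\[v(f)-u(f)\le u(g)-v(g)\le C\eta\epsilon\,v(f).\]
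Thus $\eta\le C\epsilon\eta$. So $\eta=0$, and $u=v$.
\end{proof}

We now approximate $v$ by divisorial valuations, as in \cite{LX}, and apply the criterion.

\begin{lemma}\label{rees}
Assume that $k$ is uncountable. Every open cone around $t$ contains integer vectors $\tau_1,\dots,\tau_r$, whose cone contains $t$ in its interior, with the following property. If $w_i=v_{\tau_i}$ and $I_\alpha=\{f\in R:w_i(f)\ge\alpha_i\text{ for all }i\}$, then the algebra $\bigoplus_{\alpha\in\mathbb N^r}I_\alpha$ is finitely generated.
\end{lemma}
\begin{proof}
By Kronecker's theorem, we can choose the $\tau_i$ around $t$ with $|\tau_i-n_it|<\epsilon$, for large real numbers $n_i$ and any given $\epsilon>0$. Put $\mu(u)=\inf u(f)/v(f)$, over $0\ne f\in\m$. Then $\mu(w_i)\ge n_i-C\epsilon$ and $A(w_i)\le n_i+C\epsilon$. So for small $\epsilon$ there is $0<\theta<1$ with $A(w_i)-\theta\mu(w_i)\le\frac12$ for all $i$.

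Let $\cC'$ consist of the maps $\psi(f\,\cdot)$ with $\psi\in\cC$, $0\ne f\in R$, and $v(f)\ge\theta(q-1)$. By \eqref{approx} and \eqref{rigid},
\[A_{\cC'}(u)=A(u)-\theta\mu(u)\ge(1-\theta)A(u),\]
and this supremum is approached by maps with $q\to\infty$.

Put $L=K(z_2,\dots,z_r)$, $z_1=1$, and $B_n=\bigoplus_{|\alpha|=n}I_\alpha z^\alpha\subset L$. We check the hypotheses of Theorem~\ref{criterion}. The modules $B_n$ are cut out by conditions linear in $n$, coming from the prime divisors of $X\times\mathbb P^{r-1}$ and from Gauss extensions of the $w_i$. This gives (i), with $M=\sum Rz_i$.

Let $\psi\in\cC'$, and let $\beta\in\ZZ^r$ satisfy $\sum\beta_i=0$ and $|\beta_i|\le(q-1)/2$. Define $\psi_\beta(fz^{q\alpha+\beta})=\psi(f)z^\alpha$, and let $\psi_\beta$ kill the other monomials. Let $\cD$ be the set of these maps. If $f\in I_{q\alpha+\beta}$, then $A_\psi(w_i)\le\frac12$ gives $w_i(\psi(f))>\alpha_i-1$. The $w_i$ take integer values, and $q\alpha+\beta\ge0$ forces $\alpha\ge0$. This gives (ii).

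Testing on elements $fz^\beta$, we find
\[A_\cD(w)\ge(1-\theta)A(w|_K)+\tfrac12\max_{i,j}w(z_i/z_j).\]
Given $w$, choose $j$ with $w(z_j)$ minimal. Then $w$ is nonnegative on $R[z_i/z_j]_i$, and $\sigma_w\ge w(z_j)$. Fix a transcendence basis in $R$ with map $\Phi$, and one map $\psi=\Phi^e(h\,\cdot)\in\cC'$. Let $\Psi$ be the map attached to this basis together with the $z_i/z_j$ for $i\ne j$. By \eqref{rules}, Lemma~\ref{basic}(3), and Lemma~\ref{uniformklt},
\[A_\Psi(w)=A_{\psi_0}(w)+\frac{w(h)}{q-1}+\sum_iw(z_i/z_j)\le CA_\cD(w).\]
For $0\ne g\in B_n$, the element $g/z_j^n$ divides a nonzero polynomial in the enlarged basis. So Lemma~\ref{basic}(3) gives $w(g)-n\sigma_w\le w(g/z_j^n)\le CA_\cD(w)$, which is (iii).
\end{proof}

\begin{theorem}\label{fg}
The ring $S=\gr_vR$ is finitely generated.
\end{theorem}
\begin{proof}
By Lemma~\ref{minimizer}, we may assume that $k$ is uncountable. Apply Lemma~\ref{rees} to a small cone around $t$. We require that $A(v_\tau)$, $v_\tau(b)$, and $v_\tau(f)$ for $f\in\Sigma$ be linear on it, and that $v_\tau\ge\frac34A(v_\tau)v$ there. Write $t=\sum s_i\tau_i$ and put
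\[\chi=s_1w_1\boxplus\dots\boxplus s_rw_r.\]
This filtration is $1$-compatible. By concavity of $\tau\mapsto v_\tau(f)$ we have $\frac34v\le\chi\le v$, and $\chi=v$ on $\Sigma$. The ring $\gr_\chi R$ is a quotient of the algebra in Lemma~\ref{rees}, so it is finitely generated. Its dimension is $d$. Let $\mathfrak P$ and $S'$ be the kernel and the image of $\gr_\chi R\to S$.

\emph{The prime $\mathfrak P$ is the only minimal prime of dimension $d$.} Let $\mathfrak Q$ be such a prime. The elements of $R$ with $\chi$-initial form outside $\mathfrak Q$ form a multiplicative set on which $\chi$ is additive. Lemma~\ref{dominate} gives a $1$-compatible semivaluation $u\ge\chi$ that equals $\chi$ on this set. Then $\ell_u(\lambda)\ge\dim(\gr_\chi R/\mathfrak Q)_{<\lambda}$ grows like $\lambda^d$. So $u$ has zero kernel, and $u=v$ by Lemma~\ref{finiteset}. It follows that $\mathfrak P\subset\mathfrak Q$, and hence $\mathfrak P=\mathfrak Q$.

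\emph{The localization of $\mathfrak P$ at itself is zero.} Call $f\in K^\times$ \emph{linear} if $\sum s_iw_i(f)=v(f)$. The linear elements form a group that contains $b$, the $y_i$, and $O^\times$. Linear elements of $R$ satisfy $\chi=v$. Now let $f\in R$ have $v(f)>\chi(f)$. The valuation ideals of $v$ in $O$ are generated by monomials, so $f$ is a finite sum of terms $e_\beta y^\beta$ with $e_\beta\in O^\times$ and $v(y^\beta)\ge v(f)$. These terms have a common denominator $g\in R$ that is a unit of $O$ times a power of $b$. Each $ge_\beta y^\beta$ is then a linear element of $R$. Therefore $\chi(g)=v(g)$ and
\[\chi(gf)\ge v(gf)>\chi(g)+\chi(f).\]
So the $\chi$-initial form of $g$ lies outside $\mathfrak P$ and kills that of $f$.

It follows that the module $\mathfrak P$ has support of dimension less than $d$. So $S'$ has volume $\vol(\chi)\ge\vol(v)$, which means that $\dim(S/S')_{<\lambda}=o(\lambda^d)$.

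Let $f\in S$ be nonzero and homogeneous. Counting dimensions gives a nonzero homogeneous $g\in S'$ with $gf\in S'$, so $\Frac S'=\Frac S$. The same count shows that, for $\epsilon>0$ and $j\gg0$, there is a nonzero homogeneous $g\in S'$ of degree less than $\epsilon j$ with $gf^j\in S'$. Let $E$ be a prime divisor on the normalization of $\Spec S'$. Since $g$ is a polynomial of degree at most $C\epsilon j$ in fixed generators of $S'$, B\'ezout's theorem gives $\ord_E(g)\le C_E\epsilon j$. Hence $\ord_E(f)\ge-C_E\epsilon$ for all $\epsilon>0$. So $S$ lies in the normalization of $S'$, which is finite over $S'$.
\end{proof}

It remains to study the central fiber. Extend $y_1,\dots,y_r$ to \'etale coordinates $y_1,\dots,y_d\in O$, and use them to define $\Phi$ and $\rho$. Identify $\widehat O$ with $\kappa[[y_1,\dots,y_r]]$ so that $y_{r+1},\dots,y_d\in\kappa$. The same basis defines a map $\Phi_0$ on $\Frac S$, and $\Phi$ acts on power series by applying $\Phi_0$ to each term.

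Let $X_0$ be the normalization of $\Spec S$. Put
\[\Delta_0=-\tfrac1m\operatorname{div}\big(\bar\rho\,(dy)^{\otimes m}\big),\]
and let $A_0$ be the corresponding log discrepancy. Each $\psi=\Phi^e(h\,\cdot)\in\cC$ induces a map $\bar\psi=\Phi_0^e(\bar h\,\cdot)$ on $S$, and \eqref{approx} gives $A_0=\sup A_{\bar\psi}$. So $\Delta_0$ is independent of our choices. Cartier maps extend to the normalization, because they preserve the conductor. Thus $A_{\bar\psi}\le1$ on the prime divisors of $X_0$, and $\Delta_0\ge0$.

We also write $\xi$ for the valuation of $S$ given by the $v$-degree. Then $A_0(\xi)=1$ and $\vol(\xi)=\vol(v)$.

\begin{theorem}\label{cone}
The pair $(X_0,\Delta_0)$ is klt, and $\xi$ minimizes the normalized volume at its vertex.
\end{theorem}
\begin{proof}
Let $u$ be a torus-invariant valuation on $S$ with $A_0(u)<\infty$. The series $\sum a_\beta y^\beta$ with $u(a_\beta)\ge-C(|\beta|+1)$ for some $C$ form a Henselian local ring. This ring contains $O$, since $O$ is a localization of an \'etale $k[y]$-algebra. So for small $s>0$ the formula
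\[u_s\Big(\sum a_\beta y^\beta\Big)=\min_\beta\,(\xi+su)(a_\beta y^\beta)\]
defines a Gauss valuation on $R$. For each fixed $f$ we have $u_s(f)=v(f)+su(\bar f)$ when $s$ is small. Since $\Phi$ acts term by term, $A(u_s)\le1+sA_0(u)$ for small $s$. Also $u_s\ge v$ for small $s$: by Theorem~\ref{fg}, it suffices to check this on finitely many generators of $R$ whose initial forms generate $S$. Differentiating \eqref{rigid} at $s=0$ gives
\[u(\bar f)\le d\,A_0(u)\,v(f).\]

Suppose that a nontrivial valuation $u'$ on $S$ has $A_0(u')\le0$. Let $u$ be the invariant valuation that agrees with $u'$ on homogeneous elements. Then $A_0(u)\le A_0(u')$, as $\Phi_0$ and $\bar\rho$ are homogeneous. So $u'$ vanishes on all nonzero homogeneous elements. Its center then lies in the smooth locus of $X_0$ and off $\Delta_0$, where $A_0(u')>0$. This contradiction shows that the pair is klt.

Now let $u$ be the minimizer at the vertex with $A_0(u)=1$. It is invariant by uniqueness, and it is Abhyankar. So we may choose the valuation of $\kappa$ in \eqref{okounkov} to refine $u|_\kappa$. Then $u$ is a linear function on $\Theta$, and $\vol(u)=\int_\Theta e^{-u}$.

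Let $\Theta'$ be the cone of a finitely generated subsemigroup $\Gamma'\subset\Gamma$ that generates $\ZZ^d$. Lift a basis of $S$ indexed by $\Gamma$ to $R$, using monomials in finitely many elements for the indices in $\Gamma'$. For small $s$, the valuation $u_s$ equals $\xi+su$ on those monomials and is at least $\xi$ on the other lifts. By minimality of $v$,
\[(1+s)^{-d}\int_\Theta e^{-\xi}\le\vol(u_s)\le\int_{\Theta'}e^{-\xi-su}+\int_{\Theta\setminus\Theta'}e^{-\xi}.\]
Differentiate at $s=0$ and let $\Theta'$ exhaust $\Theta$. We get $\int_\Theta ue^{-\xi}\le d\int_\Theta e^{-\xi}=\int_\Theta\xi e^{-\xi}$. Finally,
\[\vol(u)=\int_\Theta e^{-u}\ge\int_\Theta(1+\xi-u)e^{-\xi}\ge\vol(\xi).\qedhere\]
\end{proof}

This completes the proof of Theorem~\ref{A}.

\begin{corollary}\label{algebraic}
The minimal normalized volume of a klt singularity in positive characteristic is an algebraic number.
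\end{corollary}
\begin{proof}
Weights $\tau$ near $t$ define valuations $\xi_\tau$ on $S$. The function $A_0(\xi_\tau)$ is linear with rational coefficients. By Theorem~\ref{fg}, the $\ZZ^r$-graded Hilbert series of $S$ is rational, so $\vol(\xi_\tau)$ is a rational function over $\QQ$. By Theorem~\ref{cone}, the minimum is a critical value of $A_0(\xi_\tau)^d\vol(\xi_\tau)$. Critical values of a rational function over $\QQ$ are algebraic.
\end{proof}

\section{Examples}

We end with two examples showing that neither (ii) nor (iii) can be dropped from Theorem~\ref{criterion}.

\begin{example}
Let $L=k(y)$, and let $B_n$ consist of the polynomials of degree at most $n\sqrt2$. Then (i) holds, but $B$ is not finitely generated. The Cartier map that sends $y^j$ to $y^{j/p}$ for $p\mid j$ and kills the other powers satisfies (ii). Its log discrepancy at infinity is zero, so (iii) fails. The set of all Cartier maps preserving $\cO_{\mathbb P^1}$ satisfies (iii) but not (ii).
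\end{example}

\begin{example}
In Zariski's example, $Y$ is the blowup of twelve very general points on a smooth plane cubic. Let $E$ be the strict transform of the cubic, and let $P$ be the sum of $E$ and the pullback of a line. Then $P$ is nef and big, and $E$ lies in the base locus of every multiple of $P$. Since $K_Y+E\sim0$, there is a Cartier map $\phi$ preserving $\cO_Y$ with $A_\phi(\ord_E)=0$. The section ring of $P$ satisfies (i) and (ii), but it fails (iii) at $\ord_E$. So even when the conclusion of Lemma~\ref{model}(2) holds, positivity of the log discrepancy is needed for semiampleness.
\end{example}

\end{document}
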